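# Asymmetric TSP by peeling paths: a short proof with ratios 4 and 11

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vygen proved that the asymmetric traveling salesman problem can be approximated within $12+2\sqrt2+\varepsilon$ of its standard LP relaxation, and within $3+2\sqrt2+\varepsilon$ in unweighted digraphs. We give a short, self-contained proof with the better ratios $11$ and $4$. We replace Svensson's iterative algorithm, together with its subtour covers, by a greedy partition into paths and one minimum-cost circulation. The unweighted case takes about a page.

## 1. Introduction

Let $G=(V,E)$ be a strongly connected digraph with $n\ge2$ vertices and rational edge costs $c\ge 0$. A multiset $F$ of edges is *Eulerian* if every vertex has equal in-degree and out-degree in $F$. It is a *tour* if, in addition, $(V,F)$ is connected. The asymmetric traveling salesman problem (ATSP) asks for a cheapest tour.

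Write $\delta^-(U)$ and $\delta^+(U)$ for the sets of edges that *enter* and *leave* $U\subseteq V$. The edges of $\delta(U)=\delta^-(U)\cup\delta^+(U)$ *cross* $U$. A circulation $x\in\mathbb R_{\ge0}^E$ is *feasible* if

$$x(\delta^-(U))\ge 1\qquad\text{for all }\emptyset\ne U\subsetneq V,$$

or equivalently if $x(\delta(U))\ge2$ for these sets. A set $U$ is *tight* if equality holds. Let $\mathrm{LP}$ be the minimum of $c(x)=\sum_e c(e)x_e$ over all feasible circulations.

### Previous results

All ratios below are relative to $\mathrm{LP}$. Svensson [9] obtained the first constant ratio for node-weighted costs, which include unit costs. Svensson, Tarnawski and Végh [10] obtained the ratio $506$ for general costs. Traub and Vygen improved this to $22+\varepsilon$ [11], and then to $17+\varepsilon$, with $8+\varepsilon$ for unit costs [12].

The main theorem of Vygen [13] gives, for every $\alpha>3+2\sqrt2\approx5.83$, the ratio $9+\alpha$ for general costs and $\alpha$ for unit costs. Hajiaghayi and Yun [3] refined the same framework and lowered the general ratio to about $12.2604+\varepsilon$. To my knowledge, their bound for general costs and Vygen's bound for unit costs are the best known. A different route combines thin-tree rounding [1] with the recent construction of strong thin trees [7]. As noted in [3], its constant is unspecified.

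### The result

**Theorem 1.** *In deterministic polynomial time one can compute:*

* **(A)** *a tour of cost at most $\mathrm{LP}+3w(V)\le4\,\mathrm{LP}$, if there are node weights $w\ge0$ such that every edge $(u,v)$ costs $w(v)$;*
* **(B)** *a tour of cost at most $11\,\mathrm{LP}$, for arbitrary costs $c\geq 0$.*

Unit costs are the case $w\equiv1$. Since $4<3+2\sqrt2$ and $11<12+2\sqrt2$, Theorem 1 implies Vygen's theorem in full. It also improves the ATSP bound of [3].

### What is new, and what is borrowed

Vygen's proof has four parts:

1. a reduction to costs defined by a laminar family;
2. a recursive reduction to instances with a "backbone";
3. a subtour cover theorem with degree bounds;
4. Svensson's algorithm, which repeatedly computes subtour covers and merges parts of them.

The paper [13] cites the first three parts and proves a sharper form of the fourth. That part needs vertex budgets, light initializations, a potential function, $n^{O(1/\varepsilon)}$ restarts, and a charging argument across iterations.

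We replace parts 3 and 4 by a single rounding step. We greedily partition the vertices into paths $P_i$, each realizing the diameter of a strong component $S_i$ of the remaining graph. For connectivity it is then enough that each $P_i$ lies on a closed walk that leaves $S_i$. The sets $S_i$ may be nested, but one minimum-cost circulation meets all these requirements at once (Lemma 2). This argument, in Section 2, is the new idea. It needs no degree bounds and none of the devices of part 4.

The other ingredients are known. Routing a unit of flow through an auxiliary vertex before rounding is due to Svensson [9], who did it for disjoint sets. The two-layer graph in Section 3 is a version of the split graph of [10]; see also [11, 3]. Sections 4 and 5 are parts 1 and 2 above, due to [10, 11]. We prove all of these here, so no result about ATSP is assumed.

We use only the following standard tools: polynomial-time linear programming with a separation oracle, LP duality, the max-flow min-cut theorem, and integrality of minimum-cost circulations [8]. We also use that a connected undirected graph with positive edge weights has $O(n^2)$ minimum cuts [2], which can be listed in polynomial time [6].

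**Conventions.** Parallel edges are allowed and loops are deleted. Paths are simple. A path or closed walk may consist of one vertex, and we often identify a path with its vertex set. A family of sets is *laminar* if any two members are disjoint or nested. "Compute" means compute in deterministic polynomial time.

## 2. Detours and peeling: proof of Theorem 1(A)

**Lemma 2 (detours).** *Let $G$ be a digraph with costs $c\ge0$ and a circulation $x\geq 0$. For $i=1,\dots,k$, let $S_i$ be a vertex set and $P_i$ a path in $G[S_i]$ such that*

* **(a)** $x(\delta^-(S_i))\ge1$;
* **(b)** $\operatorname{dist}_G(u,v)\le c(P_i)$ *for all* $u,v\in S_i$;
* **(c)** $P_i\cap S_j=\emptyset$ *for all* $j>i$.

*Then one can compute an Eulerian multiset $F$ with*

$$c(F)\le c(x)+3\sum_{i=1}^k c(P_i)$$

*that contains, for every $i$, a closed walk traversing $P_i$ and visiting a vertex outside $S_i$.*

*Proof.* Let $P_i$ run from $s_i$ to $t_i$. Extend $G$ to a network $N$ by adding, for each $i$, a vertex $a_i$ and the following edges:

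* for every $e=(u,v)\in\delta_G^-(S_i)$, an edge $e_i=(u,a_i)$, which stands for $e$ followed by a shortest $v$–$s_i$ path in $G$;
* an edge $(a_i,t_i)$, which stands for $P_i$.

Each new edge costs as much as the walk it stands for.

We first construct a cheap fractional circulation $z$ in $N$ with one unit on every edge $(a_i,t_i)$. Start with $z=x$ and process $i=1,\dots,k$ in order, keeping this invariant:

> Before step $i$, for every $j\ge i$, the edges of $G$ entering $S_j$ carry at least one unit of $z$.

It holds initially by (a). In step $i$, select one unit of flow in total on the edges of $\delta_G^-(S_i)$. For each such edge $e=(u,v)$, move its selected flow to the $u$–$v$ walk formed by $e_i$, the edge $(a_i,t_i)$, and a shortest $t_i$–$v$ path in $G$. By (b), this walk costs

$$c(e)+\operatorname{dist}_G(v,s_i)+c(P_i)+\operatorname{dist}_G(t_i,v)\le c(e)+3c(P_i).$$

So $z$ remains a circulation, and its cost grows by at most $3c(P_i)$. The edge $(a_i,t_i)$ now carries one unit, which later steps do not change.

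If $e$ enters $S_j$ for some $j>i$, then $v\in S_j$, while $t_i\notin S_j$ by (c). Hence the $t_i$–$v$ path also enters $S_j$, and the invariant is preserved.

Now compute an integral minimum-cost circulation in $N$ with lower bound $1$ on every edge $(a_i,t_i)$. It costs at most $c(z)\le c(x)+3\sum_i c(P_i)$. Decompose it into cycles, and keep at most $k$ cycles that together visit all the $a_i$. Replace their new edges by the walks they stand for, and call the result $F$. A cycle through $a_i$ reaches $a_i$ from a vertex outside $S_i$, so it becomes the required closed walk. ∎

**Peeling.** Let $H$ be a digraph with node weights $w\ge0$ in which every edge $(u,v)$ costs $w(v)$. To *peel* $H$, do the following for $i=1,2,\dots$ until no vertex remains:

1. Let $S_i$ be the vertex set of any strong component of $H-(P_1\cup\dots\cup P_{i-1})$.
2. Choose $s,t\in S_i$, possibly equal, maximizing the distance from $s$ to $t$ in $H[S_i]$. Let $P_i$ be a shortest $s$–$t$ path in $H[S_i]$.

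By construction, conditions (b) and (c) hold in $H$ and in every supergraph of $H$. We also have:

* **(P1)** The paths $P_i$ partition $V(H)$, so $\sum_i c(P_i)\le w(V(H))$.
* **(P2)** A closed walk in $H$ that visits both $S_i$ and a vertex outside $S_i$ meets some $P_j$ with $j<i$.

Indeed, a closed walk that avoids $P_1,\dots,P_{i-1}$ stays in one strong component of the graph in step 1.

**Proof of Theorem 1(A).** Let $x$ be an optimal feasible circulation. Fix a vertex $r$ and peel $H=G-r$. Each $S_i$ is a nonempty proper subset of $V$, so (a) holds. Lemma 2 and (P1) give an Eulerian multiset $F$ with $c(F)\le \mathrm{LP}+3w(V)$.

The closed walk for $P_i$ either visits $r$ or, by (P2), meets an earlier path. By induction on $i$, every $P_i$ is connected to $r$ in $(V,F)$. Hence $F$ is a tour. Finally,

$$\mathrm{LP}=\sum_{v\in V} w(v)\,x(\delta^-(v))\ge w(V).\qquad ∎$$

## 3. Connecting to a backbone

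The same argument works when only some of the edges have node-weighted costs, provided that we can force every closed walk using another edge to visit a given set $B$. The next lemma achieves this at the price of doubling $x$.

**Lemma 3.** *Let $G=(V,E)$ be a digraph with costs $c\ge0$ and a feasible circulation $x$. Let $\emptyset\ne B\subseteq V$, and let $\mathcal H$ be a laminar family of tight sets, each of which meets $B$. Let $H$ arise from $G-B$ by deleting all edges that cross a member of $\mathcal H$. Suppose that every edge $(u,v)$ of $H$ costs $w(v)$, where $w\ge0$.*

*Then one can compute an Eulerian multiset $F$ such that every component of $(V,F)$ meets $B$ and*

$$c(F)\le2c(x)+3w(V\setminus B).$$

*Proof.* **A unit flow into each set.** For $L\in\mathcal H$, let $A_L$ consist of the vertices of $L\setminus B$ that lie in no smaller member of $\mathcal H$. The sets $A_L$ are pairwise disjoint. An edge with an end in $A_L$ belongs to $H$ if and only if both its ends are in $A_L$.

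The set $L\setminus A_L$ is nonempty because $L$ meets $B$. By feasibility and the max-flow min-cut theorem, there is a flow $f^L\le x$ of value $1$ from $V\setminus L$ to $L\setminus A_L$. We may take it to be a sum of flows on paths whose inner vertices lie in $A_L$. Then $f^L$ satisfies flow conservation on $A_L$, and

$$f^L=x\ \text{ on }\delta^-(L),\qquad f^L=0\ \text{ on }\delta^+(L).\tag{1}$$

The first equality holds because $L$ is tight. Put $f^v=f^L$ if $v\in A_L$, and $f^v=0$ if $v$ lies in no $A_L$.

**Two layers.** Split each vertex $v$ into $v^1$ and $v^0$. The copy $v^1$ receives the part $f^v$ of the flow on the edges at $v$, and $v^0$ receives the rest. Precisely, an edge $e=(u,v)$ has four copies $e^{ab}=(u^a,v^b)$, for $a,b\in\{0,1\}$, each of cost $c(e)$. With $p=f^u(e)$ and $q=f^v(e)$, set

$$\hat x(e^{11})=\min(p,q),\qquad \hat x(e^{10})=\max(p-q,0),$$

$$\hat x(e^{01})=\max(q-p,0),\qquad \hat x(e^{00})=x_e-\max(p,q).$$

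These values are nonnegative and sum to $x_e$. Of this flow, $p$ leaves $u^1$ and $q$ enters $v^1$. Both $f^v$ and $x-f^v$ are conserved at $v$, so $\hat x$ is a circulation of cost $c(x)$.

Let $\hat G$ have all the vertices $v^0,v^1$. Its edges are the copies with positive flow, together with $e^{00}$ and $e^{11}$ for every edge $e$ of $H$. For edges of $H$ we have $p=q$, so their copies in $\hat G$ never change layer. Thus $H$ lifts to two disjoint copies $H^0$ and $H^1$.

**Claim.** *A closed walk in $\hat G$ that avoids the copies of $B$ lies in $H^0$ or in $H^1$.*

Let $C$ be the projection of the walk to $G$. It suffices to show that $C$ crosses no member of $\mathcal H$. Suppose otherwise, and let $L$ be a minimal member that it crosses. Since $C$ has a vertex outside $L$ and crosses no member properly contained in $L$, it misses all such members. So all its vertices in $L$ lie in $A_L$.

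Follow the walk from an edge entering $L$ to the next edge leaving $L$. The entering edge has $q=x_e$ by (1), so it ends in layer 1. The subsequent edges inside $A_L$ belong to $H$, so the walk stays in layer 1. But the leaving edge has $p=0$ by (1), so none of its copies in $\hat G$ starts in layer 1. This contradiction proves the claim.

**Rounding.** Peel $H$. Each $S_i$ misses $B$, so $x(\delta_G^-(S_i))\ge1$. Every copy of an edge entering $S_i$ enters one of the two copies of $S_i$. Hence one of these copies, say $\hat S_i$, satisfies $2\hat x(\delta^-(\hat S_i))\ge1$. Let $\hat P_i$ be the copy of $P_i$ in the same layer.

Apply Lemma 2 to $\hat G$, the circulation $2\hat x$, and the pairs $(\hat S_i,\hat P_i)$. Let $F$ be the projection of the result to $G$. It is Eulerian, and the cost bound follows from (P1).

Consider the closed walk that traverses $\hat P_i$ and leaves $\hat S_i$. By the claim, it either meets a copy of $B$ or stays in one copy of $H$. In the latter case its projection is a closed walk in $H$ that leaves $S_i$, so it meets an earlier path by (P2). By induction on $i$, every $P_i$ is connected to $B$ in $(V,F)$. ∎

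## 4. Laminar costs

Return to the input digraph with arbitrary costs. Compute an optimal feasible circulation $x$, and delete all edges with $x_e=0$. The remaining digraph, still called $G$, is strongly connected, and $x$ is still optimal.

**Lemma 4** ([10, 11]). *One can compute a laminar family $\mathcal L$ of tight sets, weights $y_L>0$ for $L\in\mathcal L$, and $\pi\in\mathbb R^V$, such that $G[L]$ is strongly connected for every $L\in\mathcal L$ and*

$$c(e)=\pi(v)-\pi(u)+\sum_{L:\ e\in\delta^-(L)}y_L\qquad\text{for every edge }e=(u,v).\tag{2}$$

*Proof.* By LP duality and complementary slackness, (2) has a solution in which $y\ge0$ is indexed by all tight sets. Tight sets define minimum cuts of the underlying undirected graph with weights $x$, so we can list them. By solving a linear program of polynomial size, find such a solution that minimizes $\sum_L|L|\,y_L$. Let $\mathcal L$ be the support of $y$.

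Suppose that $L\in\mathcal L$ and $G[L]$ is not strongly connected. Then some strong component $L'\subsetneq L$ has $\delta^-(L')\subseteq\delta^-(L)$. Since $x$ is positive and feasible and $L$ is tight, these two edge sets are equal. Moving the weight of $L$ to $L'$ preserves (2) and contradicts minimality.

Suppose that $L,M\in\mathcal L$ intersect and neither contains the other. Let $D$ be the set of edges between $L\cap M$ and $V\setminus(L\cup M)$, in either direction. Then

$$4=x(\delta(L))+x(\delta(M))=x(\delta(L\setminus M))+x(\delta(M\setminus L))+2x(D).$$

So $D=\emptyset$, and both $L\setminus M$ and $M\setminus L$ are tight. Let $\mu=\min(y_L,y_M)$. Move weight $\mu$ from $L$ to $L\setminus M$ and from $M$ to $M\setminus L$. As $D=\emptyset$, the sum in (2) drops by $\mu$ on edges entering $L\cap M$, rises by $\mu$ on edges leaving $L\cap M$, and is otherwise unchanged. Raising $\pi$ by $\mu$ on $L\cap M$ restores (2). This again contradicts minimality. ∎

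The terms $\pi(v)-\pi(u)$ cancel on every circulation, including every tour. We may therefore assume that $\pi=0$. Then an edge pays $y_L$ for each set $L\in\mathcal L$ that it enters, and tightness gives

$$\mathrm{LP}=c(x)=\sum_{L\in\mathcal L}y_L.$$

## 5. The recursion: proof of Theorem 1(B)

This section follows Traub and Vygen [11]. Add $V$ to $\mathcal L$, with $y_V=0$.

**Paths and their weights.** For every $W\in\mathcal L$ and all $u,v\in W$, fix a $u$–$v$ path $Q_W(u,v)$ in $G[W]$ whose vertices in each member of $\mathcal L$ are consecutive. We construct these paths by induction on $|W|$. Contract the maximal members of $\mathcal L$ properly contained in $W$, take a path in the resulting strongly connected digraph, and expand each contracted vertex using a path already constructed.

The *weight* of $Q_W(u,v)$ is the sum of $y_L$ over all members $L\subseteq W$ of $\mathcal L$ that it meets. Let $B_W$ be a path of maximum weight among the $|W|^2$ paths $Q_W(u,v)$. Put

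$$\mathcal H_W=\{L\in\mathcal L:\ L\subseteq W,\ L\cap B_W\ne\emptyset\},\qquad \Delta_W=\sum_{L\in\mathcal H_W}y_L.$$

The path $Q_W(u,v)$ enters only members of $\mathcal L$ that are contained in $W$ and do not contain $u$, and it enters each at most once. Since its weight is at most $\Delta_W$,

$$c(Q_W(u,v))+\sum_{L\in\mathcal L:\ u\in L\subseteq W}y_L\ \le\ \Delta_W\qquad(u,v\in W).\tag{3}$$

**Cells.** The *children* of $W$ are the maximal members of $\mathcal L$ contained in $W\setminus B_W$. The *cells* are $V$, its children, their children, and so on. Every $L\in\mathcal L$ belongs to $\mathcal H_W$ for exactly one cell $W$, namely the smallest cell containing $L$. Hence

$$\sum_{\text{cells }W}\Delta_W=\mathrm{LP}.\tag{4}$$

**Lemma 5.** *For every cell $W$ one can compute a closed walk $C_W$ in $G[W]$ that meets every child of $W$, visits every vertex of $W$ that lies in no child, and satisfies*

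$$c(C_W)\le6\Delta_W+5\sum_{K\text{ child of }W}\Delta_K.$$

*Proof.* Throughout, $K$ ranges over the children of $W$.

**Contraction.** Form $G'$ by contracting each $K$ to a vertex $v_K$ and, if $W\ne V$, contracting $V\setminus W$ to a vertex $o$. The circulation $x$ remains feasible. Each member of $\mathcal H_W$ is a union of children and uncontracted vertices. So $\mathcal H=\mathcal H_W\setminus\{V\}$ becomes a laminar family of tight sets in $G'$, and all its members meet $B_W$. Give the edges of $G'$ the costs

$$c'(e)=\sum_{\substack{L\in\mathcal H_W\setminus\{W\}\\ e\text{ enters }L}}y_L\ +\sum_{K:\ e\text{ enters }K}\Delta_K\ +\ \begin{cases}\Delta_W&\text{if $e$ enters }W,\\0&\text{otherwise.}\end{cases}$$

By tightness, $c'(x)\le2\Delta_W+\sum_K\Delta_K$. An edge that crosses no member of $\mathcal H$ costs $\Delta_K$ if its head is $v_K$, and costs $0$ otherwise. So Lemma 3 applies with $B=B_W$, with $w(v_K)=\Delta_K$, and with $w=0$ elsewhere. It gives an Eulerian multiset $F'$ such that every component of $(V(G'),F')$ meets $B_W$ and

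$$c'(F')\le 2c'(x)+3\sum_K\Delta_K\le4\Delta_W+5\sum_K\Delta_K.$$

**Expansion.** Take a closed Euler walk of each component. Turn it into a closed walk in $G[W]$ as follows, where $u$ and $v$ denote the original ends of the edges concerned.

* At each visit to $v_K$, the walk enters $K$ at some vertex $u$ and leaves $K$ from some vertex $v$. Insert $Q_K(u,v)$.
* At each visit to $o$, the walk leaves $W$ from some vertex $u$ and re-enters $W$ at some vertex $v$. Replace these two edges by $Q_W(u,v)$.

We check that the resulting walks have total $c$-cost at most $c'(F')$. By (3), the term $\Delta_W$ of a re-entering edge pays for $Q_W(u,v)$. By (3) for $K$, the term $\Delta_K$ of an edge entering $K$ at $u$ pays both for $Q_K(u,v)$ and for all sets $L\subseteq K$ that this edge enters in $G$. Every other member of $\mathcal L$ entered by a retained edge belongs to $\mathcal H_W\setminus\{W\}$, and is paid for by the first sum in $c'$.

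Together these walks meet every child and visit all other vertices of $W$. Each of them meets $B_W$. Let $B_W$ run from $s$ to $t$, and add the closed walk formed by $B_W$ and $Q_W(t,s)$. It costs at most $2\Delta_W$ by (3), and it joins all the walks into one closed walk $C_W$. ∎

**Proof of Theorem 1(B).** There are fewer than $2n$ cells, because they form a laminar family. Let $F$ be the multiset union of the walks $C_W$ over all cells. It is Eulerian.

By induction on $|W|$, the walks of a cell $W$ and of its descendants connect all of $W$. Indeed, each child is connected by induction, and $C_W$ joins the children and the remaining vertices. Taking $W=V$ shows that $F$ is a tour.

Each cell is a child of at most one cell. Lemma 5 and (4) therefore give

$$c(F)\le(6+5)\sum_{\text{cells }W}\Delta_W=11\,\mathrm{LP}.\qquad ∎$$

## 6. Two consequences

**Vertebrate pairs.** Vygen derives his theorem from a statement about backbones [13, Theorem 3], which also follows from our proof. In that setting an edge pays $y_L$ for crossing $L$. On circulations this is the same as paying $2y_L$ for entering $L$. A backbone is a connected Eulerian subgraph whose vertex set $B$ meets all non-singleton members of $\mathcal L$.

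Apply Lemma 3 with these members as $\mathcal H$ and with $w(v)=2y_{\{v\}}$, taken to be $0$ if $\{v\}\notin\mathcal L$. It extends the backbone to a tour at additional cost at most

$$2\,\mathrm{LP}+3\sum_{v\notin B}2y_{\{v\}}.$$

The coefficient $3$ replaces Vygen's $4+2\sqrt2+\varepsilon$. The case of an empty backbone is Theorem 1(A).

**Paths.** Li [5, Theorems 1.1 and 1.3] shows that, for constants $\alpha>1$ and $\varepsilon>0$, an $\alpha$-approximation for ATSP yields an $(\alpha+\varepsilon)$-approximation for the version with prescribed endpoints, both for general costs and for unweighted digraphs. With Theorem 1 this gives the ratios $11+\varepsilon$ and $4+\varepsilon$. These two ratios are relative to the optimum; for the LP relaxation of the path version, see [4, 3].

## References

1. A. Asadpour, M. X. Goemans, A. Mądry, S. Oveis Gharan, A. Saberi. An $O(\log n/\log\log n)$-approximation algorithm for the asymmetric traveling salesman problem. *Operations Research* 65 (2017), 1043–1061.
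2. E. A. Dinitz, A. V. Karzanov, M. V. Lomonosov. On the structure of a family of minimal weighted cuts in a graph. In *Studies in Discrete Optimization*, Nauka, 1976, 290–306.
3. M. Hajiaghayi, C. Yun. A common improved bound for asymmetric TSP and path TSP. arXiv:2611.18498, 2026.
4. A. Köhne, V. Traub, J. Vygen. The asymmetric traveling salesman path LP has constant integrality ratio. *Mathematical Programming* 183 (2020), 379–395.
5. H. Li. Reducing asymmetric path TSP to asymmetric TSP. arXiv:2611.21453, 2026.
6. H. Nagamochi, K. Nishimura, T. Ibaraki. Computing all small cuts in an undirected network. *SIAM Journal on Discrete Mathematics* 10 (1997), 469–481.
7. OpenAI. A polynomial-time construction of strong thin trees. Preprint, github.com/openai/math, September 2026.
8. A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency.* Springer, 2003.
9. O. Svensson. Approximating ATSP by relaxing connectivity. *FOCS 2015*; arXiv:1502.02051.
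10. O. Svensson, J. Tarnawski, L. A. Végh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem. *Journal of the ACM* 67 (2020), Article 37.
11. V. Traub, J. Vygen. An improved approximation algorithm for the asymmetric traveling salesman problem. *SIAM Journal on Computing* 51 (2022), 139–173; arXiv:1912.00670.
12. V. Traub, J. Vygen. *Approximation Algorithms for Traveling Salesman Problems.* Cambridge University Press, 2025.
13. J. Vygen. Better approximation guarantee for Asymmetric TSP. arXiv:2603.14334, 2026.
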